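\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\itg}{\mathbb{Z}}
\newcommand{\rtn}{\mathbb{Q}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\prj}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Chow stability of smooth minimal models in arbitrary characteristic and their moduli over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

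\begin{abstract}
We prove that a smooth projective variety over an algebraically closed field of any characteristic is asymptotically Chow stable if it is canonically polarised or has numerically trivial canonical class. The same holds for polarisations close to the canonical class whenever that class is nef. It follows that the moduli spaces of bounded families of these varieties are quasi-projective over $\itg$, which extends Viehweg's theorem to positive and mixed characteristic. The proof is algebraic, and rests on a second-order estimate for linear subsystems obtained from the Frobenius morphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Mumford proposed to construct moduli spaces of polarised varieties as quotients of Chow or Hilbert schemes \cite{MFK}. This requires the Hilbert--Mumford criterion to be verified, that is, every nontrivial one-parameter subgroup must be shown to have positive Chow weight. He did so for curves in every characteristic \cite{Mum}, and Gieseker \cite{Gie} treated surfaces of general type in characteristic zero.

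In higher dimensions the published route passes through differential geometry. H.~Luo \cite{Luo} and S.~Zhang \cite{Zha} related Chow stability to the existence of a balanced metric. Donaldson \cite{Don} produced balanced metrics from a K\"ahler metric of constant scalar curvature, when the automorphism group is discrete. The latter metric is supplied by Aubin and Yau \cite{Aub,Yau} if $K_X$ is ample or numerically trivial, and by \cite{JSS,Sjo,Son} in classes near $K_X$ if $K_X$ is nef.

Our starting point is Hashimoto's anticanonical counterpart \cite{Has} of the Luo--Zhang theorem. It characterises anticanonically balanced metrics on a Fano manifold by the positivity of the Saito--Takahashi invariant $\mathrm{Ding}+\mathrm{Chow}_m$ \cite{ST}. In the absence of vector fields, it also identifies this positivity with the condition $\delta_m>1$ on the invariant of Fujita--Odaka \cite{FO}. Hashimoto points out that this last statement is algebraic, whereas its proof goes through metrics. The same is true of the Chow stability results above, and the cost is that they say nothing in positive characteristic. An algebraic proof is difficult because the Chow weight at level $m$ is a second-order quantity: it is of size $1/m$, and has to be estimated for all one-parameter subgroups at once. Odaka \cite{Oda} gave an algebraic proof of K-stability when $K_X$ is ample or trivial, but this concerns the limit $m\to\infty$ along a fixed degeneration.

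In characteristic zero, Viehweg \cite{Vie} avoided Chow stability. Using positivity theorems of Hodge-theoretic origin, he proved that polarised manifolds with semiample canonical bundle have quasi-projective moduli spaces. In positive characteristic, Patakfalvi \cite{Pat} proved the projectivity of \emph{proper} subspaces of moduli spaces of $F$-pure canonically polarised varieties, following the method of Koll\'ar \cite{Kol}. Quasi-projectivity is also known for special classes, such as abelian varieties \cite{MFK} and K3 surfaces \cite{Mau,MP}. To our knowledge, Chow stability and quasi-projectivity have both remained open in general in positive and mixed characteristic. We settle them for smooth varieties with nef canonical class.

\subsection{Statement of the results}

We say that $X$ is Chow stable with respect to a very ample line bundle $A$ if the Chow form of $X\subset\prj(H^0(X,A)^\vee)$ is properly stable for the special linear group.

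\begin{theorem}\label{thchow}
Let $P$ be a polynomial of degree $n\ge1$. There are integers $m_0$, $e_0$ and, for each $e\ge e_0$, an integer $m_0(e)$ with the following property. Let $X$ be a smooth connected projective variety over an algebraically closed field of any characteristic, and let $L$ be a very ample line bundle with Hilbert polynomial $P$.
\begin{enumerate}
\item[(i)] If $K_X\equiv cL$ for some $c\ge0$, then $X$ is Chow stable with respect to $mL$ for all $m\ge m_0$.
\item[(ii)] If $K_X$ is nef and $e\ge e_0$, then $X$ is Chow stable with respect to $m(eK_X+(n+2)L)$ for all $m\ge m_0(e)$.
\end{enumerate}
\end{theorem}

Some change of polarisation is necessary in (ii), by the examples of Ross \cite{Ros}. Smoothness cannot be relaxed to allow all KSBA stable varieties \cite{Mum,WX}.

Let $\CM$ be the stack over $\itg$ of smooth projective families $X\to S$ with geometrically connected fibres of positive dimension, equipped with a fibrewise ample section of $\mathrm{Pic}_{X/S}$. It is an algebraic stack, locally of finite type, with affine diagonal.

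\begin{theorem}\label{thmod}
Let $\CU\subset\CM$ be a locally closed substack of finite type over $\itg$. There is an open substack $\CU'\subset\CU$, containing every geometric point of $\CU$ with nef canonical class, which is separated and whose coarse moduli space is a quasi-projective scheme over $\itg$.
\end{theorem}

In particular, $\CU'=\CU$ if $\CU$ parametrises canonically polarised varieties, or polarised varieties with numerically trivial canonical class. For example, one may take all those for which a fixed multiple of the polarisation is very ample, has no higher cohomology, and has a given Hilbert polynomial. The finite type hypothesis is there because Matsusaka's big theorem is not available in positive characteristic.

The new content of these theorems lies in positive and mixed characteristic. Over $\cx$, the stability of each individual $X$ follows from the works quoted above. Theorem \ref{thmod} needs one level that works in all characteristics simultaneously, so we also prove the characteristic zero case, by reduction modulo $p$.

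The simplest of our estimates applies to the invariant considered in \cite{Has} as well. For a very ample test configuration $(\mathcal X,\mathcal L)$ of exponent $k$, let $\|\mathcal X,\mathcal L\|$ be the difference between the largest and the mean weight on $H^0(X,-kK_X)$, divided by $k$. We use the functional $J^{\mathrm{NA}}$ of \cite{BHJ}.

\begin{corollary}\label{crfano}
Let $X$ be a complex Fano manifold with $-dK_X$ very ample. Suppose that $\mathrm{Ding}\ge\sigma J^{\mathrm{NA}}$ on all test configurations, where $0<\sigma\le1$. There is a constant $C$, depending only on the Hilbert polynomial of $-dK_X$, such that for $m\ge C$ every very ample test configuration of exponent $md$ satisfies
\[
\mathrm{Ding}(\mathcal X,\mathcal L)+\mathrm{Chow}_{md}(\mathcal X,\mathcal L)\ge(\sigma-C/m)\,\|\mathcal X,\mathcal L\| .
\]
\end{corollary}

\begin{remark}
We do not prove that K-stable Fano varieties are Chow stable in positive characteristic. That would require the sharp coefficient in the term $g$ of Theorem \ref{thest}, and we only obtain a positive one.
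\end{remark}

\subsection{Organisation of the paper}

We fix conventions and recall the Chow weight in \S\ref{scpre}. The main estimate is proved in \S\ref{scfrob}. It is a global, second-order form of Lech's inequality \cite{Lec}, whose local form Mumford \cite{Mum} applied to the stability of singularities. The proof develops the familiar derivation of Lech's inequality from the inclusion $I^{[q]}\subset I^q$ (see \cite{Hun}). Two more ingredients come from commutative algebra: Lemma \ref{lmlat} is a global version of the fact that Jacobians are test elements (cf.~\cite{HH}), and Lemma \ref{lmgain} is modelled on the $F$-signature of pairs \cite{BST}. The main results are proved in \S\ref{scmain}. The inequality of Lemma \ref{lmnef} plays the role there of the estimates for the $J$-equation on minimal models in \cite{JSS,Sjo,Son}.

\section{Algebro-geometric preliminaries}\label{scpre}

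\subsection{Conventions}\label{scconv}

Let $(X,L)$ be as in Theorem \ref{thchow}, over a field $\Bbbk$, with no assumption on $K:=K_X$ for the moment. We write
\[
V:=L^n,\qquad \kappa:=\frac{K\cdot L^{n-1}}{V},\qquad R_l:=H^0(X,lL),\qquad \gamma:=\frac1{2^n\,n!}.
\]
A \emph{constant} depends only on $P$, and in particular not on $\Bbbk$. The letter $C$ stands for constants that may change from line to line, and the symbols $O(\cdot)$ and $o(\cdot)$ are uniform in the same sense.

A general projection embeds $X$ in $\prj^{2n+1}$. Hence all the pairs $(X,L)$ occur as geometric fibres of one smooth family over a scheme of finite type over $\itg$. The numbers $K^i\cdot L^{n-i}$ are therefore bounded, and we can fix a constant integer $a>3n+2$ such that both $(a-3n-2)L\pm K$ are globally generated. For $l\ge C$ we have
\begin{equation}\label{eqrr}
\dim R_l=P(l)=\frac{Vl^n}{n!}\Big(1-\frac{n\kappa}{2l}+O(l^{-2})\Big).
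\end{equation}

A \emph{model} is a normal projective variety with a birational morphism to $X$. We identify $\rtn$-Cartier $\rtn$-divisors on models with their pullbacks. We write $N\preceq N'$ if $N'-N$ is $\rtn$-linearly equivalent to an effective divisor. The following facts hold in every characteristic (see \cite{Laz} and \cite{Tak}).
\begin{itemize}
\item Products of nef classes are monotone for $\preceq$.
\item If $N,N'$ are nef, then $N'\cdot N^{n-1}\ge(N'^n)^{1/n}(N^n)^{(n-1)/n}$ (Khovanskii--Teissier) and $\vol(N-N')\ge N^n-nN^{n-1}\cdot N'$ (Siu).
\item If $N$ is big, then $\vol(N)$ is the supremum of $N'^n$ over nef $N'\preceq N$ on higher models (Fujita approximation).
\end{itemize}

\subsection{The Chow weight}

Fix $m$ and put $N:=\dim R_m$. Take a basis $s_1,\dots,s_N$ of $R_m$ and integers $0=\rho_1\le\dots\le\rho_N$ with $\rho_N>0$, and give $s_i$ the weight $\rho_i$. Let $F^{(j)}_\tau\subset R_{jm}$ be spanned by the monomials in the $s_i$ of degree $j$ and weight at most $\tau$. Set
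\begin{align*}
\bar\rho&:=\frac1N\sum_i\rho_i=\int_0^\infty\Big(1-\frac{\dim F^{(1)}_\tau}{N}\Big)d\tau,\\
J_\infty&:=\lim_{j\to\infty}\int_0^\infty\Big(1-\frac{\dim F^{(j)}_{j\tau}}{\dim R_{jm}}\Big)d\tau .
\end{align*}
The Chow weight is $(\bar\rho-J_\infty)/m$. By Mumford's form of the Hilbert--Mumford criterion \cite[Theorem 2.9 and Proposition 2.11]{Mum}, $X$ is Chow stable with respect to $mL$ if and only if $\bar\rho>J_\infty$ for all such bases and weights.

\subsection{Cuts}

\begin{definition}
A \textbf{cut} is an effective $\rtn$-Cartier $\rtn$-divisor $Z$ on a model $Y$. For a vector bundle $\CV$ on $X$, let $H^0_Z(\CV)$ be the space of global sections whose coordinates $f$ in a local frame satisfy $\ord_Ff\ge\ord_FZ$ for every component $F$ of $Z$. We write $h^0_Z(\CV)$ for its dimension, and set
\[
c_Z(l):=\dim R_l-h^0_Z(lL).
\]
A \textbf{test set} for $Z$ is a nonempty finite set $\Sigma$ of closed points of $X$ which meets the centre of every component of $Z$ and of every exceptional divisor of $Y\to X$.
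\end{definition}

The space $H^0_Z(\CV)$ is unchanged when $Z$ is pulled back to a higher model. Membership in it can be checked in any neighbourhood of a test set.

\begin{lemma}\label{lmbox}
Let $Z$ be a cut such that $M:=lL-Z$ is nef, and let $D\subset X$ be a prime divisor disjoint from a test set for $Z$. Then the image of $H^0_Z(lL)$ in $H^0(D,lL)$ has dimension at most $(M+nL)^{n-1}\cdot D/(n-1)!$.
\end{lemma}

\begin{proof}
The pullback of $D$ to $Y$ is its strict transform $D'$, which is not a component of $Z$. Choose a smooth point of $D$, and $t_0,\dots,t_{n-1}\in R_1$ such that the $y_i=t_i/t_0$ are local coordinates on $D$ at this point. The image has a basis $\{u\}$ whose Taylor expansions have distinct leading monomials, for a fixed monomial order. For $j$ sufficiently divisible, the products $u^jt_0^{nj}y^\alpha$ with $0\le\alpha_i<j$ are sections of $j(M+nL)$ on $D'$. Their leading monomials are distinct, so they are linearly independent. Divide their number by $j^{n-1}$ and apply asymptotic Riemann--Roch.
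\end{proof}

\section{Second-order estimates from the Frobenius morphism}\label{scfrob}

The following holds in every characteristic.

\begin{theorem}\label{thest}
Let $Z$ be a cut such that $M:=mL-Z$ is semiample, and put $\xi:=1-M^n/(m^nV)$. Then
\begin{equation}\label{eqlech}
c_Z(l)\ge\frac{V(l-a)^n}{n!}\,\xi\qquad\text{for } a<l\le m.
\end{equation}
Suppose further that we are given a cut $Z'\le Z$ and an effective $\rtn$-divisor $\Gamma\sim_\rtn\beta L$ on $X$ such that
\begin{equation}\label{eqgamma}
Z\le Z'+\Gamma,\qquad \mult_x\Gamma\le\tfrac12\quad\text{for all $x$ in a test set for $Z$}.
\end{equation}
Let $b\ge\beta+1$ be an integer with $m>a+b$, and set
\[
g:=\gamma\,\big(c_Z(m-a-b)-c_{Z'}(m-a-b)\big)\ge0 .
\]
Then
\begin{align}
c_Z(m)&\ge\frac{V(m-a)^n}{n!}\,\xi+g,\label{eqtail}\\
h^0_Z(mL)&\le\frac{M^n}{n!}-\frac{K\cdot M^{n-1}}{2(n-1)!}+Cm^{n-1}\min\Big\{1,\frac1{m(1-\xi)}\Big\}-g.\label{eqbulk}
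\end{align}
\end{theorem}

The error in \eqref{eqtail} is proportional to $\xi$, which is what we need for small cuts. The inequality \eqref{eqbulk} has the correct second-order term, which is what we need for large ones.

\subsection{Comparison with a trivial bundle}

Until \S\ref{scpfest} we assume $\operatorname{char}\Bbbk=p>0$. Let $q$ be a power of $p$, and let $E$ be the pushforward of $\CO_X$ under the $q$-th power Frobenius. It is a vector bundle of rank $r:=q^n$, and $H^0(E(l))=R_{ql}$. As $\Bbbk$ is perfect, this identification preserves dimensions.

Duality identifies $E^\vee$ with the pushforward of $\CO_X((1-q)K)$. Taking first Chern classes gives $-c_1(E)=c_1(E)+q^{n-1}(1-q)K$, that is,
\begin{equation}\label{eqc1}
c_1(E)\equiv r\,\frac{q-1}{2q}\,K .
\end{equation}

\begin{lemma}\label{lmlat}
Let $\Sigma\subset X$ be a nonempty finite set of closed points. There are divisors $B_1\in|aL|$ and $B_2\in|nL|$ disjoint from $\Sigma$, and a sheaf $\CG\cong\CO_X^{\oplus r}$ of rational sections of $E$, such that
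\[
E(-B_1)\subset\CG\subset E(B_2).
\]
In particular, $E^\vee(a)$ is globally generated.
\end{lemma}

\begin{proof}
Take general $t_0,\dots,t_n\in R_1$, and put $x_i:=t_i/t_0$ and $H:=\operatorname{div}t_0$. The $t_i$ have no common zero, $H$ avoids $\Sigma$, and the $x_i$ are \'etale coordinates at the points of $\Sigma$. The form $dx:=dx_1\wedge\dots\wedge dx_n$ has divisor $R-(n+1)H$, where $R\sim K+(n+1)L$ is effective and avoids $\Sigma$.

The monomials $x^\alpha$ with $0\le\alpha_i<q$ form a basis of $\Bbbk(X)$ over $\Bbbk(X)^q$. Let $\CG:=\bigoplus_\alpha\CO_X^{\,q}\,x^\alpha$. Each $x^\alpha$ has a pole of order at most $nq$ along $H$, so $\CG\subset E(B_2)$ with $B_2:=nH$.

Let $\mathcal C$ be the iterated Cartier operator on rational $n$-forms. It preserves regular forms, and satisfies $\mathcal C(f^q\varpi)=f\,\mathcal C(\varpi)$. If $f=\sum_\alpha f_\alpha^qx^\alpha$, then
\[
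f_\alpha\,dx=\mathcal C\Big(f\prod_ix_i^{\,q-1-\alpha_i}\,dx\Big).
\]
Suppose that locally $\operatorname{div}f\ge q(R+(2n+1)H)$, and let $u$ be a local equation of $R$. Then $u^{-q}f\prod_ix_i^{q-1-\alpha_i}dx$ is regular, and hence so is $u^{-1}f_\alpha\,dx$. The divisor of the latter is $\operatorname{div}f_\alpha-(n+1)H$, so $f_\alpha$ is regular. Thus $E(-R-(2n+1)H)\subset\CG$. Let $B_1$ be the sum of $R+(2n+1)H$ and a general member of $|(a-3n-2)L-K|$.

The functionals $f\mapsto f_\alpha$ are global sections of $E^\vee(B_1)\cong E^\vee(a)$, and they generate it along $\Sigma$. Since $\Sigma$ is arbitrary, the last assertion follows.
\end{proof}

\begin{lemma}\label{lmcomp}
For every cut $Z$ and every $l>a$,
\begin{equation}\label{eqcomp1}
r\,c_Z(l)\ge h^0(E(l-a))-h^0_Z(E(l-a)).
\end{equation}
There is a constant $a'$, independent of $p$ and $q$, such that if $M=mL-Z$ is nef, then
\begin{equation}\label{eqcomp2}
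r\,h^0_Z(mL)\le h^0_Z(E(m-a))+\frac r{(n-1)!}\Big(aL-\frac{q-1}{2q}K\Big)\cdot(M+a'L)^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lmlat} to a test set $\Sigma$ for $Z$. The inclusion $E(-B_1)\subset\CG$ is an isomorphism near $\Sigma$. It therefore induces an injection
\[
H^0(E(l-a))/H^0_Z(E(l-a))\hookrightarrow\big(R_l/H^0_Z(lL)\big)^{\oplus r},
\]
which gives \eqref{eqcomp1}.

For \eqref{eqcomp2}, choose divisors $B_2=C_0>C_1>\dots>C_s=-B_1$ such that each $D_i:=C_{i-1}-C_i$ is prime. All of them avoid $\Sigma$. Put
\[
U_i:=H^0_Z(\CG(m))\cap H^0(E(C_i)(m))\subset H^0_Z(E(C_i)(m)).
\]
Then $\dim U_0=r\,h^0_Z(mL)$ and $\dim U_s\le h^0_Z(E(m-a))$.

Let $r_i$ be the length of $(\CG\cap E(C_{i-1}))/(\CG\cap E(C_i))$ at the generic point of $D_i$. Restriction to $D_i$ embeds $U_{i-1}/U_i$ in $H^0(D_i,E(C_{i-1})(m))$. At the generic point of $D_i$, the image lies in a subspace of dimension $r_i$ over $\Bbbk(D_i)$. Moreover, $\sum_ir_iD_i$ is the divisor of the determinant of $E(-B_1)\to\CG$. By \eqref{eqc1},
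\begin{equation}\label{eqdelta}
\sum_ir_iD_i\equiv r\Big(aL-\frac{q-1}{2q}K\Big).
\end{equation}

We next note that $\CO_X(dL-D)$ is globally generated whenever $D$ is effective and $D\cdot L^{n-1}\le d$. Indeed, we may take $D$ prime. Given $x\in X$, a general linear projection $\phi:X\to\prj^n$ is \'etale at $x$ and satisfies $\phi^{-1}(\phi(x))\cap D\subset\{x\}$. The pullback of the hypersurface $\phi(D)$, whose degree is at most $d$, then contains $D$ and agrees with it near $x$.

Apply this to $C_{i-1}+B_1$, with $a_1:=(a+n)V$. Together with Lemma \ref{lmlat}, it shows that $E(C_{i-1})^\vee(a_1)$ is globally generated. We can thus choose $r_i$ sections of this bundle which restrict to a basis of the dual of the $r_i$-dimensional subspace above. They embed $U_{i-1}/U_i$ in the sum of $r_i$ copies of the image of $H^0_Z((m+a_1)L)$ in $H^0(D_i,(m+a_1)L)$. With $a':=a_1+n$, Lemma \ref{lmbox} gives
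\[
\dim U_{i-1}/U_i\le r_i\,\frac{(M+a'L)^{n-1}\cdot D_i}{(n-1)!}.
\]
Sum over $i$ and use \eqref{eqdelta}.
\end{proof}

\subsection{Additional sections}

A section in $H^0_Z(E(l))$ is locally of the form $\sum f_i^qe_i$, where the $e_i$ are regular and the $f_i$ vanish along $Z$. Hence
\begin{equation}\label{eqincl}
H^0_Z(E(l))\subset H^0_{qZ}(qlL).
\end{equation}
We show that this inclusion is far from being an equality.

\begin{lemma}\label{lmgain}
Let $Z'\le Z$, $\Gamma$ and $b$ be as in Theorem \ref{thest}, and let $l>b$. There are integers $r'=r'(q)$, with $r'/r\to\gamma$ as $q\to\infty$, such that
\[
h^0_Z(E(l))\le h^0_{qZ}(qlL)-r'\big(c_Z(l-b)-c_{Z'}(l-b)\big).
\]
\end{lemma}

\begin{proof}
Write $\Gamma=j^{-1}\operatorname{div}h_0$ with $h_0\in R_{j\beta}$, and put $h:=h_0^{\lceil q/j\rceil}$. Then $\operatorname{div}h\ge q\Gamma$. The degree $d$ of $h$ is at most $\beta(q+j)$, so $qb-d\ge q-j\beta$. Consider
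\[
G:=h\cdot R_{qb-d}\subset R_{qb}=H^0(E(b)).
\]
Let $x$ be a point of the test set in \eqref{eqgamma}, with local coordinates $y_1,\dots,y_n$. The fibre of $E$ at $x$ is $\CO_{X,x}/\mathfrak m_x^{[q]}$, and $\mathfrak m_x^{[q]}\subset\mathfrak m_x^q$. Since $\mult_xh\le(q+j)/2$, the products $hy^\alpha$ with $|\alpha|<(q-j)/2$ are linearly independent modulo $\mathfrak m_x^q$. The space $R_{qb-d}$ generates $(qb-d)$-jets. For large $q$, the image of $G$ in the fibre therefore has dimension at least $r'$, the number of these $\alpha$, and $r'/q^n\to\gamma$.

General elements $e_1,\dots,e_{r'}\in G$ are thus part of a local frame of $E(b)$ at every point of the test set. Consider the map
\[
H^0_{Z'}((l-b)L)^{\oplus r'}\longrightarrow R_{ql},\qquad(f_i)\longmapsto\sum_if_i^qe_i .
\]
Its image lies in $H^0_{qZ}(qlL)$, because $qZ'+q\Gamma\ge qZ$. By the choice of the $e_i$, the sum lies in $H^0_Z(E(l))$ only if every $f_i$ lies in $H^0_Z((l-b)L)$. The lemma follows from \eqref{eqincl}.
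\end{proof}

\subsection{Proof of Theorem \ref{thest}}\label{scpfest}

Suppose first that $\operatorname{char}\Bbbk>0$. For $l>0$ we have
\[
\lim_{q\to\infty}\frac{h^0(E(l))}{r}=\frac{Vl^n}{n!},\qquad
\limsup_{q\to\infty}\frac{h^0_{qZ}(qlL)}{r}\le\frac{\vol(lL-Z)}{n!}.
\]
For $0<l\le m$ we also have $\vol(lL-Z)\le\vol(\frac lm M)=Vl^n(1-\xi)$. Now divide \eqref{eqcomp1} by $r$ and let $q\to\infty$. Using \eqref{eqincl} gives \eqref{eqlech}, and using Lemma \ref{lmgain} gives \eqref{eqtail}.

In the same way, \eqref{eqcomp2} and Lemma \ref{lmgain} give
\begin{equation}\label{eqpre}
h^0_Z(mL)\le\frac{\vol(M-aL)}{n!}+\frac{(aL-K/2)\cdot(M+a'L)^{n-1}}{(n-1)!}-g .
\end{equation}
Since $M\preceq mL$ is nef and $aL\pm K$ are nef, replacing $M+a'L$ by $M$ changes the middle term by $O(m^{n-2})$. We also have $aL\cdot M^{n-1}\le aVm^{n-1}$. If $M^n=0$, then \eqref{eqbulk} follows at once.

Otherwise put $z:=aL\cdot M^{n-1}/M^n$. Every nef $N'\preceq M-aL$ satisfies
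\[
(N'^n)^{1/n}(M^n)^{(n-1)/n}\le N'\cdot M^{n-1}\le(1-z)M^n .
\]
Fujita approximation now yields
\[
\vol(M-aL)\le M^n\max\{1-z,0\}^n\le M^n\big(1-nz+n^2\min\{z,z^2\}\big).
\]
The term $-nzM^n$ cancels the contribution of $aL$ to \eqref{eqpre}. Finally,
\[
zM^n\le Cm^{n-1},\qquad z^2M^n\le\frac{Cm^{n-2}}{1-\xi},
\]
which proves \eqref{eqbulk}.

Suppose now that $\operatorname{char}\Bbbk=0$. All the data, including a model carrying $Z$ and $Z'$, the test set, and a base point free multiple of $M$, are defined over a finitely generated subring of $\Bbbk$. The geometric fibre over a general closed point is a set of data of the same kind. It has the same Hilbert polynomial, intersection numbers and multiplicities. By generic base change, it also has the same values of the finitely many dimensions occurring in the theorem. The constants depend only on $P$, so the inequalities follow from those in positive characteristic. \qed

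\section{Proof of the main results}\label{scmain}

\subsection{A numerical criterion for Chow stability}\label{sccrit}

\begin{definition}
Let $\theta\ge0$. We say that $(X,L)$ satisfies \textbf{condition $(\mathrm J_\theta)$} if every nef $\rtn$-divisor $M\preceq L$ on a model satisfies
\[
nK\cdot(L^{n-1}-M^{n-1})\le(n\kappa+\theta)(L^n-M^n).
\]
\end{definition}

Let $\omega$ be a positive integer such that $\mult_xD\le\omega l$ for all $l>0$, $D\in|lL|$ and $x\in X$. If $L_0$ is any very ample line bundle, then $\omega=L\cdot L_0^{n-1}$ has this property. In particular, so does $\omega=V$.

\begin{theorem}\label{thcrit}
If $(X,L)$ satisfies $(\mathrm J_\theta)$ with $\theta\le\gamma/(4\omega)$, then $X$ is Chow stable with respect to $mL$ for all $m$ larger than a constant.
\end{theorem}

\begin{proof}
We may assume $\omega\le V$. Fix a basis $s_i$ of $R_m$ and weights $\rho_i$ as in \S\ref{scpre}.

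\medskip
\noindent\emph{Step 1: the cuts defined by the weights.}
For rational $\tau\ge0$, consider the rational polytope
\[
\Theta_\tau:=\Big\{u\in\mathbb R_{\ge0}^N\ :\ \sum_iu_i=1,\ \sum_iu_i\rho_i\le\tau\Big\}.
\]
Choose $j$ such that $j\Theta_\tau$ has integral vertices. Let $jZ_\tau$ be the divisor defined by the base ideal of $F^{(j)}_{j\tau}$ on its normalised blow-up. For every prime divisor $F$ over $X$,
\[
\ord_FZ_\tau=\min_{u\in\Theta_\tau}\sum_iu_i\ord_F(s_i).
\]
So the cut $Z_\tau$ is independent of $j$, is convex and nonincreasing in $\tau$, and vanishes for $\tau\ge\rho_N$. The divisor $M_\tau:=mL-Z_\tau$ is semiample, and $F^{(1)}_\tau\subset H^0_{Z_\tau}(mL)$. Put
\[
\xi(\tau):=1-\frac{M_\tau^n}{m^nV},\qquad c_\tau(l):=c_{Z_\tau}(l).
\]
These functions are nonincreasing, and we extend them monotonically to real $\tau$. The inequalities below are proved for rational $\tau$, and hence hold at all points of continuity. Set $J:=\int_0^\infty\xi(\tau)\,d\tau$. We claim that
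\begin{equation}\label{eqtwo}
\bar\rho\ge\frac1N\int_0^\infty c_\tau(m)\,d\tau,\qquad J_\infty\le J .
\end{equation}

The first inequality is clear. For the second, let $\tau>0$ and take $j\ge\rho_N/\tau$ as above. The linear system $U:=F^{(j)}_{j\tau}$ contains $s_1^{j-1}R_m$, so it defines a birational map. It also generates $jM_\tau$. The span $U^i$ of its $i$-fold products therefore has dimension asymptotic to $(ij)^nM_\tau^n/n!$. For $0\le k<j$ we have $s_1^kU^i\subset F^{(ij+k)}_{(ij+k)\tau}$. Thus the integrands defining $J_\infty$ have upper limit at most $\xi(\tau)$, and Fatou's lemma proves the claim.

If $J=0$, then $\bar\rho>0=J_\infty$. From now on we assume $J>0$. By monotonicity,
\begin{equation}\label{eqmarkov}
\xi(\tau)\le J/\tau .
\end{equation}

\medskip
\noindent\emph{Step 2: the gain from convexity.}
Write $\ord_x$ for the valuation given by the multiplicity at a closed point $x$. Suppose that $\tau_*\ge0$ and $\eta\in(0,1)$ are rational, that $\eta m$ is bounded by a constant, and that
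\begin{equation}\label{eqadm}
\ord_xZ_{\tau_*}\le\frac1{2\eta}\qquad\text{for all }x\in X .
\end{equation}
For $\tau>\tau_*$, define $\tau'>\tau$ by $\tau=(1-\eta)\tau'+\eta\tau_*$. Convexity gives
\[
Z_{\tau'}\le Z_\tau\le Z_{\tau'}+\eta Z_{\tau_*}.
\]
Fix a test set for $Z_\tau$. Let $h$ be a general element of $F^{(j)}_{j\tau_*}$, with $j$ sufficiently divisible, and put $\Gamma:=(\eta/j)\operatorname{div}h$. Then $\Gamma\ge\eta Z_{\tau_*}$ and $\Gamma\sim_\rtn\eta mL$. At each point $x$ of the test set, $\mult_x\Gamma=\eta\ord_xZ_{\tau_*}\le1/2$.

Hence Theorem \ref{thest} applies to $Z=Z_\tau$ and $Z'=Z_{\tau'}$, with $b=\lceil\eta m\rceil+1$ and
\[
g(\tau)=\gamma\big(c_\tau(l)-c_{\tau'}(l)\big),\qquad l:=m-a-b .
\]
We have $d\tau=(1-\eta)\,d\tau'$. Together with \eqref{eqlech} and \eqref{eqrr}, this gives, as $m\to\infty$,
\begin{equation}\label{eqgain}
\frac1N\int_{\tau_*}^\infty g(\tau)\,d\tau=\frac{\gamma\eta}N\int_{\tau_*}^\infty c_\tau(l)\,d\tau\ge(1-o(1))\,\gamma\eta\int_{\tau_*}^\infty\xi(\tau)\,d\tau .
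\end{equation}

We use this twice. First take $\tau_*=0$ and $\eta=1/(2\omega m)$. Then \eqref{eqadm} holds, because $Z_0\le\operatorname{div}s_1$. Call the resulting function $g_1$.

For the second application, let $\varepsilon\in(0,1)$ be a rational constant, to be fixed in Step 3. Choose a rational $\tau_0$ with
\[
V\varepsilon^{-n}J\le\tau_0\le2V\varepsilon^{-n}J ,
\]
so that $\xi(\tau_0)\le\varepsilon^n/V$ by \eqref{eqmarkov}. Let $x\in X$, let $E_x$ be the exceptional divisor of its blow-up, and put $\ell:=\min\{m,\ord_xZ_{\tau_0}\}$. Then $M_{\tau_0}\preceq mL-\ell E_x$, and the latter is nef because $L$ is very ample. So $M_{\tau_0}^n\le m^nV-\ell^n$, which forces $\ord_xZ_{\tau_0}\le\varepsilon m$. We may therefore take $\tau_*=\tau_0$ and $\eta=1/(2\varepsilon m)$. Call the resulting function $g_2$.

With $J':=\int_{\tau_0}^\infty\xi\,d\tau$, the inequality \eqref{eqgain} reads
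\begin{equation}\label{eqgains}
\frac1N\int_0^\infty g_1\,d\tau\ge(1-o(1))\frac{\gamma J}{2\omega m},\qquad
\frac1N\int_{\tau_0}^\infty g_2\,d\tau\ge(1-o(1))\frac{\gamma J'}{2\varepsilon m}.
\end{equation}

\medskip
\noindent\emph{Step 3: integration.}
For $\tau>\tau_0$, we average the two instances of \eqref{eqtail} and obtain
\begin{equation}\label{eqA}
\frac{c_\tau(m)}N\ge\Big(1-\frac{C_1}m\Big)\xi(\tau)+\frac{g_1(\tau)+g_2(\tau)}{2N}.
\end{equation}
The constant $C_1$ does not depend on $\varepsilon$. We now fix $\varepsilon$ so that $\gamma/(8\varepsilon)\ge C_1$.

For $0<\tau\le\tau_0$ we use \eqref{eqbulk}. Put $\hat M:=M_\tau/m$ and $e(\tau):=\min\{1,1/(m(1-\xi(\tau)))\}$, and note that $e(\tau)\ge1/m$. By \eqref{eqrr},
\[
\frac{h^0_{Z_\tau}(mL)}N\le1-\xi+\frac1{2m}\Big(n\kappa(1-\xi)-\frac{nK\cdot\hat M^{n-1}}V\Big)+\frac{Ce(\tau)}m-\frac{g_1(\tau)}N .
\]
Condition $(\mathrm J_\theta)$ says precisely that the bracket is at most $\theta\xi$. Since $g_1\ge0$, it follows that
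\begin{equation}\label{eqB}
\frac{c_\tau(m)}N\ge\Big(1-\frac\theta{2m}\Big)\xi(\tau)-\frac{Ce(\tau)}m+\frac{g_1(\tau)}{2N}.
\end{equation}

It remains to integrate the error. Take a rational $\tau_1\in[2J,3J]$. For $\tau\ge\tau_1$ we have $1-\xi(\tau)\ge1/2$ by \eqref{eqmarkov}. For $\tau\le\tau_1$, convexity and the semiampleness of $M_0$ give $M_\tau\succeq(\tau/\tau_1)M_{\tau_1}$, and so $1-\xi(\tau)\ge\frac12(\tau/\tau_1)^n$. Therefore
\[
\int_0^{\tau_0}e(\tau)\,d\tau\le3J\int_0^1\min\Big\{1,\frac2{mu^n}\Big\}du+\frac{2\tau_0}m=o(1)\,J .
\]

Integrate \eqref{eqA} and \eqref{eqB}, and use \eqref{eqtwo} and \eqref{eqgains}. The result is
\[
m(\bar\rho-J)\ge\Big(\frac\gamma{4\omega}-\frac\theta2-o(1)\Big)J+\Big((1-o(1))\frac\gamma{4\varepsilon}-C_1\Big)J' .
\]
For $m$ larger than a constant, the first bracket is at least $\gamma/(16\omega)$ and the second is nonnegative. Hence $\bar\rho>J\ge J_\infty$.
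\end{proof}

\subsection{Proof of Theorem \ref{thchow}}

Suppose that $K\equiv cL$ with $c\ge0$, so that $\kappa=c$. For nef $M\preceq L$ we have $L\cdot M^{n-1}\ge M^n$, and thus
\[
nK\cdot(L^{n-1}-M^{n-1})\le nc\,(L^n-M^n).
\]
This is $(\mathrm J_0)$, so (i) follows from Theorem \ref{thcrit}. For (ii) we need the following inequality.

\begin{lemma}\label{lmnef}
Let $D$ be a nef and $H$ an ample $\rtn$-divisor on a smooth projective variety $X$ of dimension $n$. Let $\nu\ge0$ be an integer such that $D^i\cdot H^{n-i}=0$ for $\nu<i\le n$. Put $A:=D+H$ and
\[
\Phi(M):=\nu M^n-nD\cdot M^{n-1}.
\]
Then $\Phi(M)\le\Phi(A)$ for every nef $M\preceq A$ on a model.
\end{lemma}

\begin{proof}
If $\nu=0$, then $0\le D\cdot M^{n-1}\le D\cdot A^{n-1}=0$ and both sides vanish. If $\nu\ge n$, then
\[
nD\cdot(A^{n-1}-M^{n-1})\le nA\cdot(A^{n-1}-M^{n-1})\le\nu(A^n-M^n).
\]
So assume $n>\nu\ge1$, and argue by induction on $n$.

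Fix a large integer $j$, and put $x:=1/j$ and $A_i:=D+(1-ix)H$. Starting from $M_0:=M$, we define nef divisors $M_i\preceq A_i$ as follows. If $M_i-xH$ is big, choose a nef $M_{i+1}\preceq M_i-xH$ with $M_{i+1}^n\ge\vol(M_i-xH)-x^2$. Otherwise stop, and put $s:=i$. Since $A_j=D$ is not big, $s<j$.

Siu's inequality gives $M_i^n-M_{i+1}^n\le nx\,M_i^{n-1}\cdot H+x^2$ for $i<s$, and $M_s^n\le nx\,M_s^{n-1}\cdot H$. From $M_{i+1}+xH\preceq M_i$ we get
\[
D\cdot M_i^{n-1}-D\cdot M_{i+1}^{n-1}\ge(n-1)x\,D\cdot M_{i+1}^{n-2}\cdot H .
\]
Summing these inequalities yields
\[
\Phi(M)\le nx\sum_{i=1}^s\big(\nu M_i^{n-1}-(n-1)D\cdot M_i^{n-2}\big)\cdot H+C'x,
\]
where $C'$ is independent of $j$.

Apply the induction hypothesis on a general member of a very ample multiple of $H$. It bounds the $i$-th summand by $\psi(1-ix)$, where
\begin{align*}
\psi(y)&:=\big(\nu(D+yH)^{n-1}-(n-1)D\cdot(D+yH)^{n-2}\big)\cdot H\\
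&\phantom{:}=\sum_{k\le\nu}(\nu-k)\binom{n-1}k\,y^{n-1-k}\,D^k\cdot H^{n-k}.
\end{align*}
This is nonnegative for $y\ge0$, so we may extend the sum to $i=j$. Letting $j\to\infty$ gives
\[
\Phi(M)\le n\int_0^1\psi(y)\,dy=\Phi(A)-\Phi(D)=\Phi(A),
\]
since $D^n=0$.
\end{proof}

Now let $K$ be nef, and put $H:=(n+2)L$ and $A:=eK+H$ with $e\ge1$. Keeler \cite[Theorem 1.1]{Kee} proved, in every characteristic, that $K+(n+1)L+H'$ is very ample whenever $H'$ is ample. Taking $H'=(e-1)K+L$ shows that $A$ is very ample.

Let $\nu$ be the largest $i$ with $K^i\cdot H^{n-i}>0$, and apply Lemma \ref{lmnef} with $D=eK$. For nef $M\preceq A$ it gives
\[
nK\cdot(A^{n-1}-M^{n-1})\le\frac\nu e\,(A^n-M^n).
\]
Thus $(X,A)$ satisfies $(\mathrm J_\theta)$ with
\[
\theta=\frac\nu e-\frac{nK\cdot A^{n-1}}{A^n}=\frac1{eA^n}\sum_{i<\nu}(\nu-i)\binom ni e^i\,K^i\cdot H^{n-i}\le\frac C{e^2},
\]
where we used $A^n\ge e^\nu$. On the other hand, for $(X,A)$ we may take $\omega=A\cdot L^{n-1}\le Ce$. Hence $\theta\le\gamma/(4\omega)$ as soon as $e$ exceeds a constant $e_0$. For fixed $e$, the Hilbert polynomial of $A$ takes finitely many values, by \S\ref{scconv}. Theorem \ref{thcrit} applied to $(X,A)$ now proves (ii). \qed

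\subsection{Proof of Theorem \ref{thmod}}

We may assume that $\CU$ is connected. Choose $d$ such that $dL$ is very ample for every geometric point $(X,L)$ of $\CU$. By Theorem \ref{thchow} (ii), there are $e$ and $m$ such that, whenever $K_X$ is nef, the bundle
\[
A:=m\big(eK_X+(n+2)dL\big)
\]
is very ample, has no higher cohomology, and embeds $X$ as a Chow stable variety. The first two properties define an open substack of $\CU$, on which $h^0(X,A)$ is a constant $N$. On this substack, the Chow form \cite[Chapter 5, \S4]{MFK} defines a morphism to $[\prj(W)/\mathrm{PGL}_N]$, where $W$ is the $\itg$-module of Chow forms of the relevant degree.

By Seshadri's theorem \cite{Ses}, the stable points of the geometric fibres of $\prj(W)$ form an open subscheme $\prj(W)^s$. It has a quotient $Q$, quasi-projective over $\itg$, whose geometric points are the stable orbits. Let $\CU'$ be the preimage of $[\prj(W)^s/\mathrm{PGL}_N]$. It contains all points with nef canonical class.

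We check that $\CU'$ is separated. Take two families in $\CU'$ over a discrete valuation ring with uniformiser $\varpi$, and an isomorphism between their generic fibres. After extending the ring, we may assume that the polarisations are line bundles. By the theory of elementary divisors, we can choose bases of the sections of $A$ in which the isomorphism is the matrix $\mathrm{diag}(\varpi^{k_1},\dots,\varpi^{k_N})$.

Let $w,w'$ be the primitive Chow forms of the two families. Decompose them into weight vectors $w_j,w'_j$ for the cocharacter $(k_1,\dots,k_N)$. After rescaling by a unit, there is an integer $c$ such that $w'_j=\varpi^{j-c}w_j$ for all $j$. So the reduction of $w$ has only weights $\ge c$, and the reduction of $w'$ has only weights $\le c$.

Let $\bar c$ be the weight of the scalar cocharacter $\frac1N\sum_ik_i$ on $W$. If the $k_i$ are not all equal, the stability of the first reduction gives $c<\bar c$, and that of the second gives $c>\bar c$. This is absurd, so the matrix is scalar. By flatness, the two embedded families coincide. The extended isomorphism respects the polarisations, because the Picard scheme of a smooth projective family is separated. Thus the diagonal of $\CU'$ is proper, and being affine it is finite.

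By the Keel--Mori theorem \cite{KM}, $\CU'$ has a coarse moduli space $U'$, which is a separated algebraic space of finite type over $\itg$. The induced morphism $U'\to Q$ is quasi-finite. Indeed, the orbit of the Chow form determines $(X,A)$, and $A$ determines $L$ up to the finitely many line bundles of order dividing $m(n+2)d$. A separated quasi-finite morphism of algebraic spaces is quasi-affine, by Zariski's main theorem. Hence $U'$ is a quasi-projective scheme over $\itg$. \qed

\subsection{Proof of Corollary \ref{crfano}}

Take $L=-dK_X$. A very ample test configuration of exponent $md$ is given by a basis of $R_m$ and weights $\rho_i$, where $\rho_i$ measures the distance of the $i$-th weight from the largest one. In this notation (cf.~\cite{BHJ}),
\[
\|\mathcal X,\mathcal L\|=\frac{\bar\rho}{md},\qquad J^{\mathrm{NA}}=\frac{J_\infty}{md},\qquad\mathrm{Chow}_{md}=\frac{\bar\rho-J_\infty}{md}.
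\]
Step 1 of the proof of Theorem \ref{thcrit} does not use $(\mathrm J_\theta)$. Together with \eqref{eqlech}, it gives $\bar\rho\ge(1-C/m)J_\infty$. Hence, for $m\ge2C$,
\[
md\,(\mathrm{Ding}+\mathrm{Chow}_{md})\ge\bar\rho-(1-\sigma)J_\infty\ge(\sigma-2C/m)\,\bar\rho ,
\]
as required. \qed

\end{document}
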